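# Space-time regularity of the semigeostrophic equations and continuity of the velocity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the periodic semigeostrophic equations with density bounded away from zero and infinity, the time derivatives of the potentials are known to be Hölder continuous in space, with a small exponent. In two dimensions we prove that they are Lipschitz on the space-time graph of the optimal map. The potentials are therefore $C^{1,\beta}$ jointly in space and time for every exponent $\beta$ that is valid in space, and we show by example that the time derivative need not be more regular than the gradient. We also prove that the physical velocity, previously known to lie in $L^{1+\kappa}$, is Hölder continuous. In every dimension we obtain joint $C^{1,\gamma}$ regularity. With no lower bound on the density, we construct Eulerian solutions of finite kinetic energy on the torus and on uniformly convex domains.

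## 1. Introduction

### 1.1. Setting

Let $n\ge2$, $\mathbb T^n=\mathbb R^n/\mathbb Z^n$ and $Jv=(-v_2,v_1,0,\dots,0)$. The dual semigeostrophic system is

$$\partial_t\rho+\operatorname{div}(\rho U)=0,\qquad U=J(y-\nabla P^*_t),\qquad \det D^2P_t^*=\rho_t,\qquad \rho_0=\rho^0. \tag{1.1}$$

Here $\rho^0$ is a bounded probability density, $P_t^*$ is convex, and $p^*=P^*-|y|^2/2$ is periodic. We write $P_t$ for the Legendre transform of $P^*_t$ and set $p=P-|x|^2/2$.

A *solution* has bounded density, is weakly continuous in time, and satisfies the transport equation in distributions and the Monge–Ampère equation in the Aleksandrov sense. Global solutions exist [BB, ACDF1]. Since $U$ is bounded, BV and divergence free, every solution preserves the upper and lower bounds of $\rho^0$ [A]. Uniqueness is not known, and our results hold for every solution.

We normalize by $\int p_t=0$. Theorems 1 and 2 also hold with the normalization $\int P_t^*=0$ of [Le]; see §4.4.

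The equations in physical space, for the pressure $p$ and the velocity $u$, are

$$\partial_t\nabla p+\sum_j\partial_j(u_j\nabla p)+u=J\nabla p,\qquad \operatorname{div}u=0. \tag{1.2}$$

Formally,

$$u=(\partial_t\nabla P^*+D^2P^*\,U)\circ\nabla P. \tag{1.3}$$

### 1.2. Previous results

Suppose that

$$0<\lambda\le\rho^0\le\Lambda. \tag{1.4}$$

Loeper [Lo] proved $\partial_tP,\partial_tP^*\in L^\infty_tC^\alpha_x$ when $\rho^0$ is close to $1$. Le [Le, Theorem 1.2] proved this under (1.4) for $n=2$. Cui, Gu, Le, Wang and Zhou [CGLWZ] recently proved it for $n=3$, and extended the underlying linear estimate to all dimensions. The exponent $\alpha$ in these results comes from the Caffarelli–Gutiérrez Harnack inequality. They give no continuity of $\partial_tP$ in time.

Ambrosio, Colombo, De Philippis and Figalli [ACDF1] showed that, under (1.4), the field (1.3) is integrable on $\mathbb T^2$ and solves (1.2). It belongs to $L^\infty_tL^{1+\kappa}_x$ for a small $\kappa>0$ [F]. Mooney and Sen [MS] proved that the velocity is locally bounded in the special case of rotating waves.

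In three-dimensional convex domains, [ACDF2] constructs Eulerian solutions with $u\in L^1_{\rm loc}$, assuming that $\rho^0$ is locally bounded below on all of $\mathbb R^3$ and decays at infinity. The case of compactly supported $\rho^0$ is posed there as an open problem.

### 1.3. New results

Under (1.4), the letters $C$ and $\gamma$ denote positive constants depending only on $n,\lambda,\Lambda$.

**Theorem 1.** *Let $n=2$ and assume (1.4). For every solution, $P$ and $P^*$ are $C^1$ on $[0,\infty)\times\mathbb R^2$, and the following hold.*

*(a) If $y=\nabla P_t(x)$ and $y'=\nabla P_{t'}(x')$, then*

$$|\partial_tP(t,x)-\partial_tP(t',x')|=|\partial_tP^*(t,y)-\partial_tP^*(t',y')|\le C\big(|t-t'|+|x-x'|+|y-y'|\big).$$

*(b) For every $\beta\in(0,1]$,*

$$\|p\|_{C^{1,\beta}([0,\infty)\times\mathbb T^2)}\le C\Big(1+\sup_t\,[\nabla p_t]_{C^\beta(\mathbb T^2)}\Big).$$

*Moreover $|D^2_{t,x}P|\le C|D_x^2P|$ a.e., where $D^2_{t,x}$ is the full distributional space-time Hessian. Both statements also hold for $p^*$ and $P^*$.*

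*(c) The velocity (1.3) satisfies $\|u\|_{C^\gamma([0,\infty)\times\mathbb T^2)}\le C$.*

*(d) For every $\beta\in(0,1)$ there is a datum satisfying (1.4) for some $\lambda,\Lambda$, such that $\nabla p_0^*\in C^\beta$ but $\partial_tP^*(0,\cdot)\notin C^{\beta'}$ for every $\beta'>\beta$. In particular $\partial_tP^*\notin L^\infty((0,t_0);C^{\beta'})$ for every $t_0>0$.*

By (b), the spatial $C^{1,\beta}$ and $W^{2,m}$ estimates for the Monge–Ampère equation hold in space-time with the same exponents. In particular $\partial_t^2P,\ \partial_t^2P^*\in L^\infty_tL_x^{1+\kappa}$. The exponent in Le's theorem can be taken to be the full spatial Hölder exponent of the optimal maps.

**Theorem 2.** *Let $n\ge2$ and assume (1.4). Every solution satisfies*

$$\|p\|_{C^{1,\gamma}([0,\infty)\times\mathbb T^n)}+\|p^*\|_{C^{1,\gamma}([0,\infty)\times\mathbb T^n)}\le C .$$

*With the velocity $u$ constructed in Theorem 3, also $\|\partial_t^2p+\operatorname{div}(u\,\partial_tp)\|_{L^\infty_tL^2_x}\le C$.*

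The last theorem needs no lower bound on the density. It also covers a bounded convex domain $\Omega$ of volume one. In that setting, $\rho_t$ has compact support in $\mathbb R^n$, locally uniformly in $t$. The Monge–Ampère equation in (1.1) is replaced by $(\nabla P_t)_\#(dx|_\Omega)=\rho_t$, with $P_t$ convex and $P_t^*(y)=\sup_{x\in\Omega}(x\cdot y-P_t(x))$. Such solutions exist for every bounded, compactly supported $\rho^0$ [BB].

**Theorem 3.** *Let $n\ge2$ and assume only $0\le\rho^0\le\Lambda$.*

*(a) Every solution on $\mathbb T^n$ satisfies $p\in C^1([0,\infty);L^1)$. There is a field $u$ such that (1.2) holds in distributions and $\int|u_t|^2\le n\Lambda/4$ for a.e. $t$.*

*(b) If $\Omega$ is smooth and uniformly convex, then for every solution there is $u\in L^\infty_{\rm loc}([0,\infty);L^2(\Omega))$ such that (1.2) holds in distributions and $u\cdot\nu=0$ weakly on $\partial\Omega$.*

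### 1.4. Method and quoted tools

We regard (1.2) at each fixed time as an elliptic system for $(\partial_tp,u)$. The main observation is that $D^2P\,(Du-J)$ has *constant* antisymmetric part. This structure is lost if $U$ is treated as an arbitrary bounded field, as it is in [Lo, Le, CGLWZ].

Several ingredients have precedents.

- Subtracting $J$ amounts to using a rotating frame, which [MS] do in dual variables.
- Lemma 4(i) is a periodic version of the flux estimates of Letrouit–Manole [LM] and Han–Zhu [HZ]. Its use of the Brascamp–Lieb inequality follows [DM].
- The idea of combining the partial Legendre transform with Bauman's inequality is due to Wang and Zhou [WZ], who treated the homogeneous linearized Monge–Ampère equation. In §3.1 we prove the inhomogeneous estimate that we need.

Besides classical linear elliptic theory, we use the following results.

**(T1)** [CE, C1, DFS, Sch] Each probability density $\rho$ on $\mathbb T^n$ has a unique periodic, mean-zero $p$ such that $P$ is convex and $(\nabla P)_\#dx=\rho$. It is smooth if $\rho$ is smooth and positive. If $\lambda\le\rho\le\Lambda$, then $p$ and $p^*$ are bounded by $C$ in $C^{1,\gamma}\cap W^{2,1+\kappa}$, where $\kappa=\kappa(n,\lambda,\Lambda)>0$.

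**(T2)** [Le, Theorem 1.3] for $n=2$, and [CGLWZ, Theorem 1.1] for $n\ge3$. Let $\varphi$ be smooth and convex on $\mathbb R^n$ with $\lambda\le\det D^2\varphi\le\Lambda$, and let $S_h$ denote its sections centered at $y_0$, assumed bounded. If $\operatorname{div}(\operatorname{cof}D^2\varphi\,\nabla w)=\operatorname{div}F$, then

$$|w(y)-w(y_0)|\le C'\big(\|F\|_{L^\infty(S_{2h})}+\|w\|_{L^2(S_{2h})}\big)|y-y_0|^\gamma\qquad(y\in S_h).$$

Here $C'$ depends on $n,\lambda,\Lambda,h$ and a bound for $\operatorname{diam}S_{4h}$.

**(T3)** [Ba] Let $(a_{ij})$ be smooth and uniformly elliptic on $\mathbb R^2$. If $W_1,W_2>0$ solve $\partial_{ij}(a_{ij}W)=0$ in $B_R$, then

$$\sup_{B_{R/2}}\frac{W_1}{W_2}\le C'\inf_{B_{R/2}}\frac{W_1}{W_2},$$

where $C'$ depends only on the ellipticity constants. This is Bauman's Harnack inequality for normalized adjoint solutions, applied to $W_1$ and to $W_2$.

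## 2. The velocity equation at a fixed time

Let $\mathcal S_\Lambda$ be the set of smooth, periodic, mean-zero $p$ such that

$$H:=D^2P=I+D^2p>0,\qquad \det H\ge1/\Lambda .$$

This set is convex, because $\det^{1/n}$ is concave. Let $\mathcal S_{\lambda,\Lambda}$ be the subset on which also $\det H\le1/\lambda$. Integrals are over $\mathbb T^n$ unless otherwise indicated.

Convexity and periodicity give $|\partial_ip|\le\frac12$ and $\operatorname{osc}p\le n/8$. Every principal minor of $H$ has integral $1$. Hence

$$\int\operatorname{tr}H=n,\qquad\int\operatorname{tr}H^{-1}\le\Lambda\int\operatorname{tr}\operatorname{cof}H= n\Lambda. \tag{2.1}$$

We write $(Da)_{ij}=\partial_ja_i$. For vector fields $a,b$ and a function $g$,

$$\partial_{ij}(a_ib_j)=\operatorname{tr}(Da\,Db)+\operatorname{div}a\operatorname{div}b+a\cdot\nabla\operatorname{div}b+b\cdot\nabla\operatorname{div}a, \tag{2.2}$$

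$$\int\operatorname{tr}(Da\,Db)=\int\operatorname{div}a\operatorname{div}b,\qquad \int g\operatorname{tr}(J\,Da)=\int J\nabla g\cdot a. \tag{2.3}$$

Fix $p\in\mathcal S_\Lambda$. For a smooth field $b$, let $\Pi_pb$ be the mean-zero solution $r$ of

$$\operatorname{div}\big(H^{-1}(\nabla r-b)\big)=0.$$

For a smooth mean-zero function $f$, define $\chi,\xi,T$ by

$$\xi=H^{-1}\nabla\chi,\qquad\operatorname{div}\xi=f,\qquad\int\chi=0,\qquad T=H^{1/2}D\xi\,H^{-1/2}. \tag{2.4}$$

**Lemma 4.** *(i) The matrix $T$ is symmetric, $\|T\|_2=\|f\|_2$, and $\|\xi\|_2\le C_n\|f\|_2$.*

*(ii) $\|\Pi_pb\|_2\le C_n\|b\|_2$ and $\|\nabla\Pi_pb\|_1\le n\sqrt\Lambda\,\|b\|_\infty$.*

*(iii) If $p\in\mathcal S_{\lambda,\Lambda}$, then $\|\Pi_pb\|_{C^\gamma}\le C\|b\|_\infty$.*

*Proof.* (i) The matrix $H\,D\xi=D^2\chi-(\xi\cdot\nabla)H$ is symmetric, so $T$ is symmetric. By (2.3), $\int|T|^2=\int\operatorname{tr}(D\xi)^2=\int f^2$.

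Let $\mu$ be the probability measure on $\mathbb R^n$ proportional to $e^{-P}dx$. The Brascamp–Lieb inequality [BL] gives $\operatorname{Var}_\mu\chi\le\int H^{-1}\nabla\chi\cdot\nabla\chi\,d\mu$. The periodization of $\mu$ has density between two positive dimensional constants. Therefore

$$\|\chi\|_2^2\le C_n\int H\xi\cdot\xi=-C_n\int f\chi,$$

and so $\int H\xi\cdot\xi\le C_n\|f\|_2^2$. By (2.2),

$$\int|\xi|^2=\int H\xi\cdot\xi-\int D^2p\,\xi\cdot\xi=\int H\xi\cdot\xi-\int p\,(|T|^2-f^2)+2\int f\,\xi\cdot\nabla p .$$

The right side is at most $C_n\|f\|_2^2+C_n\|f\|_2\|\xi\|_2$, which proves (i).

(ii) Put $r=\Pi_pb$. Testing its equation with $\chi$ gives $-\int rf=\int b\cdot\xi$, so the first bound follows from (i). The second is Loeper's estimate. Testing with $r$ gives $\int H^{-1}\nabla r\cdot\nabla r\le\int H^{-1}b\cdot b$. Now use $|\nabla r|^2\le(\operatorname{tr}H)\,H^{-1}\nabla r\cdot\nabla r$, Cauchy–Schwarz and (2.1).

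(iii) By a change of variables, $w=r\circ\nabla P^*$ solves

$$\operatorname{div}(\operatorname{cof}D^2P^*\,\nabla w)=\operatorname{div}\big(\det D^2P^*\;b\circ\nabla P^*\big).$$

Since $p^*$ and $\nabla p^*$ are bounded, there is $h=h(n)$ such that $B_{\sqrt n}(y_0)\subset S_h\subset S_{4h}\subset B_{C_n}(y_0)$ for every center $y_0$. Apply (T2) and (ii), and then compose with $\nabla P$, using (T1). ∎

Define $q=q[p]=\Pi_p(J\nabla p)$ and $u=u[p]=H^{-1}(J\nabla p-\nabla q)$. Thus

$$\nabla q+Hu=J\nabla p,\qquad\operatorname{div}u=0. \tag{2.5}$$

This is (1.2) with $q$ in place of $\partial_tp$. Put $M=Du-J$. Differentiating (2.5) gives

$$HM=\Sigma-J,\qquad \Sigma:=-D^2q-(u\cdot\nabla)H+JH-HJ. \tag{2.6}$$

The matrix $\Sigma$ is symmetric. Therefore

$$H^{1/2}MH^{-1/2}=S-A,\qquad S=H^{-1/2}\Sigma H^{-1/2},\qquad A=H^{-1/2}JH^{-1/2},$$

with $S$ symmetric and $A$ antisymmetric. In particular,

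$$\operatorname{tr}M^2=|S|^2-|A|^2,\qquad \operatorname{tr}(M\,D\xi)=S:T. \tag{2.7}$$

**Lemma 5.** *For $p\in\mathcal S_\Lambda$ we have $\|S\|_2^2+2=\|A\|_2^2\le2\Lambda$ and $\|u\|_2^2\le n\Lambda/4$.*

*Proof.* Let $H''=(H_{ij})_{i,j\ge3}$, with $\det H''=1$ when $n=2$. By Jacobi's formula for complementary minors,

$$|A|^2=2\big((H^{-1})_{11}(H^{-1})_{22}-(H^{-1})_{12}^2\big)=\frac{2\det H''}{\det H}\le2\Lambda\det H''. \tag{2.8}$$

Thus $\|A\|_2^2\le2\Lambda$. Since $\operatorname{tr}J^2=-2$,

$$\operatorname{tr}(Du)^2=|S|^2+2-|A|^2+2\operatorname{tr}(J\,Du). \tag{2.9}$$

Integrating and using (2.3) proves the first assertion.

Next multiply (2.9) by $p$ and integrate. By (2.2), the left side becomes $\int (H-I)u\cdot u$. By (2.3) and (2.5), the last term becomes $2\int J\nabla p\cdot u=2\int Hu\cdot u$. Hence

$$\int|u|^2+\int Hu\cdot u=\int p\,\big(|A|^2-|S|^2-2\big).$$

The bracket has mean zero, so we may replace $p$ by $p-\min p$. The right side is then at most $\operatorname{osc}p\,\|A\|_2^2\le n\Lambda/4$. ∎

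Integrating (2.5) gives $\int u=0$. When $n=2$ we can therefore write $u=J\nabla\psi$, where $\psi=\psi[p]$ is periodic with mean zero. With $\operatorname{curl}a=\partial_1a_2-\partial_2a_1$, a direct computation in the plane gives

$$\operatorname{curl}(HJ\nabla\phi)=\operatorname{cof}H:D^2\phi=\operatorname{div}(\operatorname{cof}H\,\nabla\phi). \tag{2.10}$$

**Lemma 6.** *Along a smooth curve in $\mathcal S_\Lambda$, with derivatives denoted by dots,*

$$\int f\dot q=\int\dot p\,\big(S:T+u\cdot\nabla f\big) \tag{2.11}$$

*for every smooth mean-zero $f$. For $p,p'\in\mathcal S_\Lambda$,*

$$\|q[p]-q[p']\|_{W^{-1,2}}\le C_n\sqrt\Lambda\,\|p-p'\|_\infty. \tag{2.12}$$

*If $n=2$, then also*

$$\|\psi[p]-\psi[p']\|_2\le2\Lambda\|p-p'\|_\infty. \tag{2.13}$$

*Proof.* Differentiating (2.5) gives $\nabla\dot q+H\dot u=J\nabla\dot p-D^2\dot p\,u$. By (2.2) and (2.3), every smooth field $a$ satisfies

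$$\int(\nabla\dot q+H\dot u)\cdot a=-\int\dot p\,\big(\operatorname{tr}(M\,Da)+u\cdot\nabla\operatorname{div}a\big). \tag{2.14}$$

Take $a=\xi$. Since $\int H\dot u\cdot\xi=\int\dot u\cdot\nabla\chi=0$, we get (2.11). Integrating along the segment from $p$ to $p'$ and using Lemmas 4 and 5 gives (2.12).

For $n=2$, use (2.10) to choose $a=J\nabla\phi$ with $\operatorname{curl}(Ha)=f$. The left side of (2.14) is then $-\int f\dot\psi$.

The antisymmetric part of $H\,Da$ is $\frac f2J$, so that of $N=H^{1/2}Da\,H^{-1/2}$ is $\frac f2A$. By (2.3), $\int\operatorname{tr}N^2=0$, so the symmetric and antisymmetric parts of $N$ have equal $L^2$ norms. By (2.8),

$$\|N\|_2^2=\tfrac12\int f^2|A|^2\le\Lambda\|f\|_2^2.$$

Since $\|S-A\|_2^2\le4\Lambda$, (2.14) gives $\|\dot\psi\|_2\le2\Lambda\|\dot p\|_\infty$. Integrating along the segment proves (2.13). ∎

## 3. Two estimates in the plane

In this section $n=2$, $p\in\mathcal S_{\lambda,\Lambda}$, and $d=\det H\in[1/\Lambda,1/\lambda]$. Numerical subscripts on $P$, $\psi$ and $s$ denote $x$-derivatives.

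The partial Legendre map $z=Z(x)=(P_1(x),x_2)$ is a diffeomorphism of $\mathbb R^2$. It commutes with integer translations and satisfies $|Z(x)-x|\le\frac12$. We have

$$dz=P_{11}\,dx,\qquad\partial_{z_1}=\frac1{P_{11}}\partial_1,\qquad\partial_{z_2}=\partial_2-\frac{P_{12}}{P_{11}}\partial_1 .$$

Set

$$B=\begin{pmatrix}P_{22}/P_{11}&-2P_{12}/P_{11}\\0&1\end{pmatrix}.$$

Completing the square gives

$$|\nabla\zeta|_B^2:=B\nabla\zeta\cdot\nabla\zeta=\frac{\operatorname{cof}H\,\nabla\zeta\cdot\nabla\zeta}{P_{11}}=d\,(\partial_{z_1}\zeta)^2+(\partial_{z_2}\zeta)^2. \tag{3.1}$$

Moreover,

$$L\zeta:=\operatorname{div}_x(B^{\mathsf T}\nabla_x\zeta)=d\,\partial_{z_1}^2\zeta+\partial_{z_2}^2\zeta. \tag{3.2}$$

Indeed, the two operators have the same principal part by (3.1). Both annihilate $1$, $z_1$ and $z_2$, because $B^{\mathsf T}\nabla P_1=(P_{22},-P_{12})$ and $B^{\mathsf T}e_2=e_2$ are divergence free.

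### 3.1. Hölder continuity of the velocity

**Proposition 7.** *There is $\alpha=\alpha(\lambda,\Lambda)\in(0,1)$ such that $\|u[p]\|_{C^\alpha(\mathbb T^2)}\le C$.*

*Proof.* Taking the curl of (2.5) gives $\operatorname{cof}H:D^2\psi=\Delta P-2$. Thus $s=\psi-|x|^2/2$ solves

$$\operatorname{cof}H:D^2s=-2.$$

It follows that $B\nabla s_1=(-2/P_{11}-s_{22},\,s_{12})$, and hence

$$\operatorname{div}(B\nabla s_1)=-2\,\partial_1(1/P_{11}).$$

Fix $z_0$, and for $0<R\le2$ let $D_R=Z^{-1}(B_R(z_0))$. This is a smooth domain of diameter at most $5$. Write $s_1=h+v$ in $D_R$, where $\operatorname{div}(B\nabla h)=0$ and $v=0$ on $\partial D_R$.

*Step 1: the homogeneous part.* Let $W=1/P_{11}$. For every test function $\zeta$ we have $\int hW\,L\zeta\,dz=\int h\,L\zeta\,dx=0$, and the same holds with $1$ in place of $h$. So $W$ and $hW$ are adjoint solutions for the uniformly elliptic operator (3.2).

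Apply (T3) to the quotients of $(h-\inf h)W$ and $(\sup h-h)W$ by $W$. Together with the maximum principle, this gives $\theta=\theta(\lambda,\Lambda)<1$ such that

$$\operatorname{osc}_{D_{R/2}}h\le\theta\operatorname{osc}_{D_R}h\le\theta\operatorname{osc}_{D_R}s_1 .$$

*Step 2: $|v|\le CR^{1/2}$.* In this step, integrals are over $D_R$ with respect to $dx$. We have

$$\int B\nabla v\cdot\nabla\phi=-2\int\partial_{z_1}\phi\qquad(\phi\in W^{1,2}_0(D_R)). \tag{3.3}$$

For $k\ge0$, put $v_k=(v-k)_+$ and $E_k=\{v>k\}$. Let $\zeta\ge0$ be the strong solution of $-L\zeta=\mathbf 1_{E_k}$ with zero boundary values. The Aleksandrov–Bakelman–Pucci estimate in the $z$ variables, followed by Hölder's inequality and (T1), gives

$$\sup\zeta\le CR\Big(\int_{E_k}P_{11}\Big)^{1/2}\le CR\,|E_k|^\delta,\qquad\delta=\frac{\kappa}{2(1+\kappa)} .$$

Testing the equation for $\zeta$ with $\zeta$ and with $v_k^2$ gives

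$$\int|\nabla\zeta|_B^2=\int_{E_k}\zeta,\qquad 2\int v_k\,B\nabla v\cdot\nabla\zeta=\int v_k^2 .$$

Now take $\phi=v_k\zeta$ in (3.3). By (3.1),

$$\frac12\int v_k^2+\int\zeta|\nabla v_k|_B^2\le2\sqrt\Lambda\int\big(\zeta|\nabla v_k|_B+v_k|\nabla\zeta|_B\big).$$

Young's inequality yields $\int v_k^2\le20\Lambda\int_{E_k}\zeta$. Hence

$$(l-k)^2|E_l|\le CR\,|E_k|^{1+\delta}\qquad(l>k\ge0).$$

Since $|E_0|\le C$, Stampacchia's iteration lemma [St] gives $v\le CR^{1/2}$. The same argument applies to $-v$.

*Step 3: conclusion.* Steps 1 and 2 give

$$\operatorname{osc}_{D_{R/2}}s_1\le\theta\operatorname{osc}_{D_R}s_1+CR^{1/2}. \tag{3.4}$$

Take $R=2$. The set $D_1$ contains a fundamental domain, and $s_1=\psi_1-x_1$. So $\operatorname{osc}_{\mathbb T^2}\psi_1\le\theta\operatorname{osc}_{\mathbb T^2}\psi_1+C$. Since $\psi_1$ has mean zero, $|\psi_1|\le C$.

Iterating (3.4) shows that $s_1$ is uniformly Hölder continuous in $z$, and hence in $x$ by (T1). Interchanging the two coordinates gives the same result for $\psi_2$. ∎

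### 3.2. A bound for the second time derivative

**Proposition 8.** *For every smooth mean-zero $f$, with $T$ as in (2.4),*

$$\Big|\int q\;S:T\Big|\le C\|f\|_1 .$$

*Proof.* *Step 1: an identity.* Put $G=J\nabla p$. Since $\partial_iM_{ij}=0$, every field $a$ satisfies $\operatorname{tr}(M\,Da)=\operatorname{div}(Ma)$. By (2.7) and (2.5),

$$\int q\,S:T=\int(Hu-G)\cdot M\xi .$$

By (2.6), $(HM)^{\mathsf T}=HM+2J$. Hence $Hu\cdot M\xi=\nabla\chi\cdot Mu+2\,\xi\cdot Ju$. Also $\operatorname{div}(Mu)=\operatorname{tr}M^2+2+\operatorname{tr}(J\,Du)$. Therefore

$$\int Hu\cdot M\xi=-\int\chi\,(\operatorname{tr}M^2+2)-\int J\nabla\chi\cdot u+2\int\xi\cdot Ju .$$

Since $DG\,\xi=J\nabla\chi-J\xi$, another integration by parts gives

$$-\int G\cdot M\xi=\int f\,G\cdot u+\int J\nabla\chi\cdot u+\int\xi\cdot J(u-G).$$

Adding these, and setting $d\mu=(\operatorname{tr}M^2+2)\,dx$, we obtain

$$\int q\,S:T=\int f\,G\cdot u+\int\xi\cdot J(3u-G)-\int\chi\,d\mu .$$

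The fields $G$ and $u$ are bounded. It remains to bound $\|\xi\|_1$ and $|\int\chi\,d\mu|$ by $C\|f\|_1$.

*Step 2: the flux.* By (3.1), $\chi$ solves

$$\partial_{z_1}^2\chi+\partial_{z_2}(d^{-1}\partial_{z_2}\chi)=f/P_{11}$$

on the $z$-torus. This equation is uniformly elliptic, and its right side has $L^1(dz)$ norm $\|f\|_1$. Stampacchia's duality estimate [St] gives

$$\|\nabla_z\chi\|_{L^m(dz)}\le C_m\|f\|_1\qquad(1\le m<2). \tag{3.5}$$

Since $\operatorname{cof}H$ is divergence free, (3.1) also shows that $x_1$, as a function of $z$, solves

$$\partial_{z_1}(d\,\partial_{z_1}x_1)+\partial_{z_2}^2x_1=0.$$

As $|x_1-z_1|\le\frac12$, the estimates of Caccioppoli and Meyers [Me] bound $\nabla_zx_1=(1,-P_{12})/P_{11}$ in $L^{2+\gamma}(dz)$. In particular, $Z^{-1}$ is uniformly Hölder continuous. Finally,

$$\xi=(\partial_{z_1}\chi)\,e_1+d^{-1}(\partial_{z_2}\chi)\,(-P_{12},P_{11}).$$

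By Hölder's inequality and (3.5),

$$\|\xi\|_1\le C\int|\nabla_z\chi|\,(1+|\nabla_zx_1|)\,dz\le C\|f\|_1 .$$

*Step 3: the measure $\mu$.* Fix $x_0$ and $R\le\frac14$, and put $\tilde u=u-u(x_0)-J(x-x_0)$. By (2.2), $\operatorname{tr}M^2=\partial_{ij}(\tilde u_i\tilde u_j)$. Let $\eta\geq0$ be a standard cutoff for $B_R(x_0)\subset B_{2R}(x_0)$. Proposition 7 gives

$$\int\eta\operatorname{tr}M^2=\int D^2\eta\,\tilde u\cdot\tilde u\le CR^{2\alpha}.$$

By (2.7) and (2.8), $\operatorname{tr}M^2\ge-2\Lambda$. Hence $|\mu|(B_R(x_0))\le CR^{2\alpha}$. Since $Z^{-1}$ is Hölder continuous, $\omega=Z_\#|\mu|$ satisfies $\omega(B_R)\le CR^\sigma$ for all balls in the torus and some $\sigma=\sigma(\lambda,\Lambda)\in(0,1)$.

The function $z\mapsto\omega(B_R(z))$ has $L^1$ norm at most $CR^2$ and supremum at most $CR^\sigma$. Fix $m\in(2-\sigma,2)$ with conjugate exponent $m'$, and let $c$ be the $dz$-average of $\chi$. Decomposing the estimate

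$$|\chi(z)-c|\le C\int\frac{|\nabla_z\chi(z')|}{\operatorname{dist}(z,z')}\,dz'$$

dyadically, we get

$$\int|\chi-c|\,d\omega\le C\sum_{j\ge0}2^j\int|\nabla_z\chi|\,\omega(B_{2^{-j}}(z))\,dz\le C\|\nabla_z\chi\|_{L^m}\sum_{j\ge0}2^{j(1-\sigma/m-2/m')}.$$

The series converges because $m>2-\sigma$. By Lemma 5, $\mu$ has total mass zero. Thus (3.5) gives $|\int\chi\,d\mu|=|\int(\chi-c)\,d\mu|\le C\|f\|_1$. ∎

## 4. Weak solutions on the torus

### 4.1. Approximation and proof of Theorem 3(a)

Mollification destroys the relation between $U$ and $P^*$ on which (2.6) depends. We show that the resulting error vanishes in the limit.

Mollify $\rho$ and $\rho U$ with the periodic heat kernel in space and a one-sided mollifier in time. Call the results $\rho^\varepsilon$ and $\rho^\varepsilon V^\varepsilon$. They are smooth, and

$$\partial_t\rho^\varepsilon+\operatorname{div}(\rho^\varepsilon V^\varepsilon)=0,\qquad0<\rho^\varepsilon\le\Lambda,\qquad|V^\varepsilon|\le C_n .$$

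Under (1.4) we also have $\rho^\varepsilon\ge\lambda$.

Let $p_t^\varepsilon\in\mathcal S_\Lambda$ be the potential of $\rho^\varepsilon_t$ given by (T1). It is smooth in $t$ by the implicit function theorem. For every $t$ we have $\rho_t^\varepsilon\rightharpoonup\rho_t$, so compactness and uniqueness give $p^\varepsilon_t\to p_t$ uniformly. The Legendre transforms also converge uniformly, and by convexity both gradients converge a.e. The same argument shows that $t\mapsto p_t$ is continuous in $L^\infty\cap W^{1,2}$.

For smooth periodic $\zeta$, differentiate $\int\zeta(\nabla P^\varepsilon)\,dx=\int\zeta\rho^\varepsilon\,dy$ in time. This gives

$$\int(H^\varepsilon)^{-1}\nabla(\zeta\circ\nabla P^\varepsilon)\cdot\big(\nabla\partial_tp^\varepsilon-V^\varepsilon\circ\nabla P^\varepsilon\big)=0 .$$

Thus $\partial_tp^\varepsilon=\Pi_{p^\varepsilon}(V^\varepsilon\circ\nabla P^\varepsilon)$.

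Put $q^\varepsilon=q[p^\varepsilon]$, $u^\varepsilon=u[p^\varepsilon]$ and $U^\varepsilon=J(y-\nabla(P^\varepsilon)^*)$. Since $U^\varepsilon\circ\nabla P^\varepsilon=J\nabla p^\varepsilon$,

$$r^\varepsilon:=\partial_tp^\varepsilon-q^\varepsilon=\Pi_{p^\varepsilon}\big((V^\varepsilon-U^\varepsilon)\circ\nabla P^\varepsilon\big).$$

Both $\rho^\varepsilon V^\varepsilon$ and $\rho^\varepsilon U^\varepsilon$ converge to $\rho U$ in $L^1_{\rm loc}$. By Lemma 4(ii), for every $t_0$,

$$\int_0^{t_0}\|r_t^\varepsilon\|_2^2\,dt\le C_n\int_0^{t_0}\!\!\int|V^\varepsilon-U^\varepsilon|^2\rho^\varepsilon\le C_n\int_0^{t_0}\!\!\int|\rho^\varepsilon V^\varepsilon-\rho^\varepsilon U^\varepsilon|\longrightarrow0. \tag{4.1}$$

By (2.12), for every $t$ the functions $q_t^\varepsilon$ converge in $W^{-1,2}$ to some $q_t$, and

$$\|q_t-q_{t'}\|_{W^{-1,2}}\le C_n\sqrt\Lambda\,\|p_t-p_{t'}\|_\infty. \tag{4.2}$$

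By Lemma 4(ii), the $q_t$ are bounded in BV, which embeds compactly in $L^1$. Hence $q\in C([0,\infty);L^1)$. By (4.1), $\partial_tp=q$.

By Lemma 5, a subsequence of $u^\varepsilon$ converges weakly-$*$ in $L^\infty_tL^2_x$ to a divergence-free field $u$ with $\|u_t\|_2^2\le n\Lambda/4$. Write (2.5) as

$$\partial_t\nabla p^\varepsilon+\sum_j\partial_j(u_j^\varepsilon\nabla p^\varepsilon)+u^\varepsilon=J\nabla p^\varepsilon+\nabla r^\varepsilon. \tag{4.3}$$

Since $\nabla p^\varepsilon\to\nabla p$ strongly in $L^2_{\rm loc}$, the limit is (1.2). ∎

### 4.2. Proof of Theorem 2

Assume (1.4). We use the following inequality, obtained by mollifying at scale $\delta\in(0,1)$:

$$\|F\|_\infty\le C\delta^\gamma[F]_{C^\gamma}+C\delta^{-1-n/2}\|F\|_{W^{-1,2}}. \tag{4.4}$$

By Lemma 4(iii), $q_t^\varepsilon$ and $r_t^\varepsilon$ are bounded in $C^\gamma$. Hence $q_t^\varepsilon\to q_t$ uniformly for each $t$. By (4.1) and (4.4), also $\int_0^{t_0}\|r^\varepsilon_t\|_\infty\,dt\to0$.

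Since $q$ is bounded,

$$\|p_t^*-p^*_{t'}\|_\infty=\|p_t-p_{t'}\|_\infty\le C|t-t'|. \tag{4.5}$$

By (4.2) and (4.5), each of $q$, $\nabla p$ and $\nabla p^*$ is Lipschitz in time with values in $W^{-1,2}$. Each is also bounded in $C^\gamma_x$. By (4.4), all three are jointly Hölder continuous.

Passing to the limit in $\partial_t(P^\varepsilon)^*=-\partial_tp^\varepsilon\circ\nabla(P^\varepsilon)^*$ gives

$$w:=\partial_tP^*=-q\circ\nabla P^*. \tag{4.6}$$

So $w$ is jointly Hölder continuous too. This proves the first assertion.

Let $\phi\in C_c^\infty((0,\infty)\times\mathbb T^n)$. Apply (2.11) to the curve $p^\varepsilon_t$ with $f=\phi(t,\cdot)-\int\phi(t,\cdot)$, and recall that $\partial_tp^\varepsilon=q^\varepsilon+r^\varepsilon$ and $\int q^\varepsilon_t=0$. The terms containing $r^\varepsilon$ tend to zero, because $S^\varepsilon:T^\varepsilon$ and $u^\varepsilon$ are bounded in $L^\infty_tL^1_x$. Therefore

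$$-\iint q\,(\partial_t\phi+u\cdot\nabla\phi)=\lim_{\varepsilon\to0}\iint q^\varepsilon\,S^\varepsilon:T^\varepsilon. \tag{4.7}$$

By Lemmas 4 and 5, the right side is bounded in absolute value by $C\int\|\phi(t,\cdot)\|_2\,dt$. This proves the second assertion. ∎

### 4.3. Proof of Theorem 1(a)–(c)

Now let $n=2$. The $C^1$ regularity follows from Theorem 2.

*The velocity.* By (2.13) and Proposition 7, $u_t^\varepsilon\to u_t$ uniformly for every $t$, and $\|u_t\|_{C^\alpha}\le C$. By (2.13) and (4.5), $u$ is Lipschitz in time with values in $W^{-1,2}$. So (4.4) makes $u$ jointly Hölder continuous.

By (T1), the spatial Hessians of $P_t^\varepsilon$ and $(P_t^\varepsilon)^*$ converge weakly in $L^{1+\kappa}$. Pass to the limit in (2.5), and in the chain rule for $q^\varepsilon\circ\nabla(P^\varepsilon)^*$. For every $t$ we obtain, a.e. in space,

$$\nabla q=J\nabla p-D^2P\,u,\qquad\nabla w=u\circ\nabla P^*-D^2P^*\,U. \tag{4.8}$$

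The second identity shows that $u$ is the field (1.3). This proves (c).

*Part (a) at a fixed time.* For $p\in\mathcal S_{\lambda,\Lambda}$, the map $x\mapsto x+\nabla P(x)$ is a diffeomorphism of $\mathbb R^2$. In this new variable, the gradient of $q[p]$ is

$$(I+H)^{-1}(J\nabla p-Hu).$$

Its length is at most $|\nabla p|+|u|\le C$. Applying this to $p^\varepsilon_t$ and passing to the limit gives

$$|q_t(x)-q_t(x')|\le C\big(|x-x'|+|\nabla P_t(x)-\nabla P_t(x')|\big). \tag{4.9}$$

*Different times.* By (4.7) and Proposition 8, $|\partial_tq+\operatorname{div}(uq)|\le C$. Together with (4.8), this shows that the continuous map $F=(q,\nabla p)$ lies in $W^{1,1}_{\rm loc}$ in space-time and satisfies

$$|\partial_tF+(u\cdot\nabla)F|\le C\quad\text{a.e.},\qquad\sup_t\|\nabla F_t\|_1\le C. \tag{4.10}$$

We claim that for all $t,t'\ge0$ and all $x$ there is a point $\bar x$ with

$$|\bar x-x|+|F(t',\bar x)-F(t,x)|\le C|t-t'|. \tag{4.11}$$

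Let $u^{(\delta)}$ be the spatial mollification of $u$, and let $X^\delta$ be its flow map from time $t$ to time $t'$. The flow preserves Lebesgue measure, and $|X^\delta(a)-a|\le C|t-t'|$. Integrating (4.10) along the flow gives, for a.e. $a$,

$$|F(t',X^\delta(a))-F(t,a)|\le C|t-t'|+e^\delta(a),$$

where $\|e^\delta\|_1\le C|t-t'|\,\|u^{(\delta)}-u\|_\infty\to0$. We can therefore choose such points $a_\delta\to x$ with $e^\delta(a_\delta)\to0$. Since $F$ is continuous, any limit point $\bar x$ of $X^\delta(a_\delta)$ satisfies (4.11).

Combining (4.11) with (4.9) at time $t'$ proves the inequality in (a). The equality in (a) is (4.6).

*The Hölder bounds in (b).* By (4.9), $[F_t]_{C^\beta}\le C(1+[\nabla p_t]_{C^\beta})$. By (4.11),

$$|F(t,x)-F(t',x)|\le C|t-t'|+C\,[F_{t'}]_{C^\beta}|t-t'|^\beta.$$

Since $F$ is bounded, this proves the estimate for $p$.

When $y=\nabla P_t(x)$ we have $(w,\nabla p^*)(t,y)=-F(t,x)$. So (4.9) and (4.11) also hold in the dual variables, and the same argument applies to $p^*$.

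*The Hessian bounds in (b).* For $P$, the bound follows from (4.8), (4.10) and $|D^2P|\ge\Lambda^{-1/2}$.

For $P^*$, (4.8) shows that $\nabla P^*\in W^{1,1}_{\rm loc}$ in space-time, and that $(\partial_t+U\cdot\nabla)\nabla P^*=u\circ\nabla P^*$ is bounded. By (a), $w$ is a Lipschitz function of $(t,y,\nabla P^*)$, so $w\in W^{1,1}_{\rm loc}$ as well. At every point where both maps are approximately differentiable, (a) gives

$$|\partial_ew|\le C\big(|e|+|\partial_e\nabla P^*|\big)\qquad\text{for all }e\in\mathbb R^{1+2}.$$

Taking $e=(1,U)$ yields

$$|\partial_tw+U\cdot\nabla w|\le C. \tag{4.12}$$

Together with (4.8), this gives $|D^2_{t,y}P^*|\le C|D_y^2P^*|$. ∎

### 4.4. The other normalization

Passing to the normalization of [Le] replaces $(P,P^*)$ by $(P+c,P^*-c)$, where $c'(t)=\int w_t\,dy$. By Theorem 2, $c'$ is bounded and Hölder continuous. For $n=2$ it is Lipschitz, by (4.12) and $\operatorname{div}U=0$. So the estimates of Theorems 1 and 2 are unaffected, apart from the last bound in Theorem 2, which for $n\ge3$ we assert only when $\int p_t=0$.

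## 5. Proof of Theorem 1(d)

We use the example of X.-J. Wang [W]. With $m=1+1/\beta>2$, it is

$$V(y)=\begin{cases}|y_2|^m+\dfrac{m^2-1}{m(m-2)}\,y_1^2|y_2|^{2-m},&|y_1|\le|y_2|^{m-1},\\[2mm] \dfrac1{2m}\,y_2^2|y_1|^{1-\beta}+\dfrac{4m-5}{2(m-2)}\,|y_1|^{1+\beta},&|y_1|\ge|y_2|^{m-1}.\end{cases}$$

This function is convex and belongs to $C^{1,\beta}_{\rm loc}$. It is locally $C^{1,1}$ away from the origin, and $\det D^2V$ lies between two positive constants.

For small $c>0$, choose a smooth, uniformly convex $\varphi$ such that $\varphi-|y|^2/2$ is periodic and $\varphi=|y|^2/2+cy_2$ on $B_{1/4}$. On that ball, replace $\varphi$ by

$$cy_2+\widetilde{\max}\big(|y|^2/2,\ \delta(V+1)\big).$$

Here $\widetilde{\max}$ is a regularized maximum. It is smooth and convex, its partial derivatives are nonnegative and sum to one, and it equals the maximum when its arguments differ by at least $\delta/2$.

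For small $\delta$, the new function equals $\varphi$ near $\partial B_{1/4}$ and equals $cy_2+\delta(V+1)$ near $0$. In between, its Hessian is bounded and uniformly positive. Extend the modification periodically and call the result $P_0^*$. Then $\rho^0=\det D^2P^*_0$ is a probability density satisfying (1.4), and $\nabla p_0^*\in C^\beta$.

For small $y_1>0$, the function $P_0^*$ is smooth near $(y_1,0)$. At that point,

$$\nabla P_0^*=(c'y_1^\beta,\,c),\qquad\partial_{12}P^*_0=0,\qquad U_1=c,$$

for some $c'>0$. By (4.8), any solution with this datum satisfies

$$\partial_1w_0(y_1,0)=-c\,\partial_{11}P_0^*(y_1,0)+O(1).$$

Hence

$$w_0(y_1,0)-w_0(0,0)=-cc'y_1^\beta+O(y_1).$$

So $w_0\notin C^{\beta'}$ for $\beta'>\beta$. Since $w$ is continuous up to $t=0$, it cannot belong to $L^\infty((0,t_0);C^{\beta'})$. ∎

## 6. Proof of Theorem 3(b)

Since $t\mapsto\nabla p_t$ is continuous in $L^2(\Omega)$, velocities constructed on consecutive time intervals can be concatenated. So we work on a bounded interval. Let $\mathcal B$ be a ball whose interior contains the supports of the $\rho_t$, with a fixed margin, on a slightly longer interval. Constants may now depend on $\Omega$, $\mathcal B$ and $\Lambda$.

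With a compactly supported space-time mollifier $\eta_\varepsilon$, one-sided in time, define on $\overline{\mathcal B}$

$$\rho^\varepsilon=(1-\varepsilon)\,\rho*\eta_\varepsilon+\frac{\varepsilon}{|\mathcal B|}\le\Lambda,\qquad\rho^\varepsilon V^\varepsilon=(1-\varepsilon)\,(\rho U)*\eta_\varepsilon .$$

The continuity equation holds, and $V^\varepsilon$ is uniformly bounded and vanishes near $\partial\mathcal B$.

The Brenier map between smooth positive densities on smooth, uniformly convex domains is a smooth diffeomorphism up to the boundary [C2, U]. Its potential depends smoothly on $t$ by the implicit function theorem; see [CDK] for this linearization. Thus the potentials $P^\varepsilon$ are smooth on $\overline\Omega$, with $\det H\ge1/\Lambda$.

Define $\Pi_p$, $q$, $u$ and $\xi$ as in §2, now with conormal boundary conditions, so that $u\cdot\nu=\xi\cdot\nu=0$. All the pointwise identities of §2 remain valid.

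Choose $g\in C^\infty(\overline\Omega)$ with $D^2g\ge I$ and $g=0$ on $\partial\Omega$. Then $g\le0$. For a smooth field $a$ tangent to $\partial\Omega$, two integrations by parts give

$$\int_\Omega|a|^2\le\int_\Omega D^2g\,a\cdot a=\int_\Omega g\,\partial_{ij}(a_ia_j).$$

Taking $a=\xi$ and using (2.2), we get

$$\|\xi\|_2^2\le\int_\Omega g\,(|T|^2-f^2)-2\int_\Omega f\,\xi\cdot\nabla g .$$

As $g\le0$, this gives $\|\xi\|_2\le C\|f\|_2$. By duality, as in Lemma 4(ii), $\|\Pi_pb\|_2\le C\|b\|_2$.

Taking $a=u$ and using (2.9), we get

$$\|u\|_2^2\le\int_\Omega g\,(|S|^2+2-|A|^2)+2\int_\Omega J\nabla g\cdot u\le C\|A\|_2^2+C\|u\|_2 .$$

By (2.8), $\|A\|_2^2\le2\Lambda\int_\Omega\det H''$. For $n=2$ this integral equals $1$. For $n\ge3$, on each slice where $x_1,x_2$ are constant, $\det H''$ is the Jacobian of the map $(P_3,\dots,P_n)$. This map is injective and takes values in a projection of $\mathcal B$. By the area formula, $\int_\Omega\det H''\le C$.

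Thus $\|u^\varepsilon_t\|_2\le C$, and (4.1) holds by the same argument as before. Passing to a weak limit in (4.3) gives (1.2). Finally, the identity $\int_\Omega u^\varepsilon\cdot\nabla\phi=0$ for all $\phi\in C^\infty(\overline\Omega)$ passes to the limit and gives the boundary condition. ∎
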